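\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\def\R{\mathbb R}
\def\Z{\mathbb Z}

\title{Spherical joins and the energy of links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Agol, Marques and Neves used min-max theory to show that a non-split link has M\"obius cross energy at least $2\pi^2$, with equality only for conformal images of the standard Hopf link. We give a short elementary proof of their theorem, including the case of equality.
\end{abstract}

\maketitle

\section{Introduction}

A {\it link} in $\R^3$, or in the unit sphere $S^3\subset\R^4$, will mean a pair of rectifiable closed curves $(\gamma_1,\gamma_2)$ whose images $\Gamma_1$ and $\Gamma_2$ are disjoint. The curves may have self-intersections. The link is {\it split} if some smoothly embedded $2$-sphere in its complement separates $\Gamma_1$ from $\Gamma_2$. Its {\it M\"obius cross energy} is
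$$
E(\gamma_1,\gamma_2)=\int_{S^1\times S^1}\frac{|\gamma_1'(s)||\gamma_2'(t)|}{|\gamma_1(s)-\gamma_2(t)|^2}\,ds\,dt,
$$
where $|\cdot|$ is the Euclidean norm. This quantity is conformally invariant \cite{freedman-he-wang}, and Gauss's linking integral bounds it from below by $4\pi|{\rm lk}(\gamma_1,\gamma_2)|$.

The standard Hopf link consists of the great circles
$$
\hat\gamma_1(s)=(\cos s,\sin s,0,0)\quad\mbox{and}\quad\hat\gamma_2(t)=(0,0,\cos t,\sin t),
$$
and has energy $2\pi^2$. Freedman, He and Wang \cite{freedman-he-wang} conjectured that no non-split link has less. He \cite{he} showed that the least energy is attained by a link isotopic to the Hopf link. Starting from this reduction, Agol, Marques and Neves \cite{agol-marques-neves} settled the conjecture. Their argument, the only one we know of, rests on the Almgren--Pitts theory and on the area bound for minimal surfaces in $S^3$ from the solution of the Willmore conjecture \cite{marques-neves}.

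We give an elementary proof of their result:

\subsection{Main Theorem}{\em Every non-split link $(\gamma_1,\gamma_2)$ in $\R^3$ satisfies
$$E(\gamma_1,\gamma_2)\geq 2\pi^2.$$
If equality holds, then some conformal map $F:\R^3\rightarrow S^3$ takes $(\gamma_1,\gamma_2)$ to $(\hat\gamma_1,\hat\gamma_2)$, up to orientation and reparametrization of the curves.}

\subsection{Remark} Non-split links with linking number zero are treated together with all the others, so the theorem of He is not needed. Nor do we need the existence or regularity of minimizers. The most advanced tool we use is the area formula for Lipschitz maps.

\medskip

The argument runs as follows. Let $(\gamma_1,\gamma_2)$ be a non-split link in $S^3$, and let $L_i$ be the length of $\gamma_i$.
\begin{itemize}
\item The convex hulls of $\Gamma_1$ and $\Gamma_2$ in $\R^4$ have a common point. A conformal map moves it to the origin, and then $L_1,L_2\geq 2\pi$.
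\item The geodesic arcs from $\Gamma_1$ to $-\Gamma_2$ cover almost all of $S^3$, so they sweep out a volume of at least $2\pi^2$.
\item An inequality in one variable bounds this volume from above by $\frac{\pi}{2}E(\gamma_1,\gamma_2)-\frac{\pi-2}{4}L_1L_2$.
\end{itemize}
The last two steps yield
$$
E(\gamma_1,\gamma_2)\geq 4\pi+\frac{\pi-2}{2\pi}L_1L_2.
$$
The right-hand side is not conformally invariant, and the first step makes it at least $2\pi^2$.

Several ingredients come from earlier work. The map that parametrizes our arcs is the one-parameter subfamily $v=0$ of the canonical family of \cite{agol-marques-neves}. There the areas of the slices are estimated, while here we estimate the volume they sweep out. The kernel in Section \ref{join} is that of the linking integral on $S^3$, due to DeTurck and Gluck \cite{deturck-gluck} and Kuperberg \cite{kuperberg}, and we compute it as Shonkwiler and Vela-Vick \cite{shonkwiler-vela-vick} do. Kuperberg also obtained a sharp inequality for the volume of a join, in indefinite signature, by pointwise comparison with a linking integrand. Bounding the energy by counting crossings in projections goes back to \cite{freedman-he-wang}. Lemma \ref{hemisphere} is classical. We give Horn's proof \cite{horn}, and the lemma has been applied to linked curves in connection with Gehring's problem \cite{edelstein-schwarz}. Centering by a conformal map is familiar from Li and Yau \cite{li-yau}, and a different normalization of non-split links, with $L_i\geq 2\pi/3$, appears in \cite{li-li}. What we add is the sharp normalization of Proposition \ref{normalization}, the comparison of Lemma \ref{kernel}, and the observation that together they give the theorem.

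\section{Conformal normalization}

Neither component of a non-split link is constant, since a point can be enclosed in a small sphere. We always parametrize the components with constant positive speed, so they are Lipschitz. We write $d$ for the intrinsic distance of $S^3$, so that $\langle x,y\rangle=\cos d(x,y)$ and $|x-y|^2=2-2\cos d(x,y)$.

Suppose that a smooth map $F$ satisfies
\begin{equation}\label{chord}
|F(x)-F(y)|^2=\mu(x)\mu(y)|x-y|^2
\end{equation}
for a positive continuous function $\mu$. Letting $y\to x$ gives $|DF_x(v)|=\mu(x)|v|$. Thus $F$ is conformal, and $E(F\circ\gamma_1,F\circ\gamma_2)=E(\gamma_1,\gamma_2)$ because the factors of $\mu$ cancel in the integrand.

The inverse stereographic projection $\R^3\to S^3$ satisfies \eqref{chord} with $\mu(x)=2/(1+|x|^2)$. It takes non-split links to non-split links, because a splitting sphere in $S^3$ can be moved off the pole by a small rotation. We may therefore work in $S^3$. All convex hulls are taken in $\R^4$.

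\subsection{Lemma}\label{hemisphere}{\em A rectifiable closed curve in $S^3$ whose convex hull contains the origin has length at least $2\pi$.}

\begin{proof}
Suppose the length $L$ is less than $2\pi$, and let $a,b$ divide the curve into two arcs of length $L/2$. Any point $x$ of the curve lies on one of these arcs, so $d(a,x)+d(x,b)\leq L/2<\pi$. Hence
$$
\langle x,a+b\rangle=\cos d(a,x)+\cos d(x,b)>0.
$$
The linear function $\langle\,\cdot\,,a+b\rangle$ is then positive on the whole convex hull, which therefore misses the origin.
\end{proof}

\subsection{Proposition}\label{normalization}{\em For every non-split link $(\gamma_1,\gamma_2)$ in $S^3$ there is a diffeomorphism $T:S^3\to S^3$ satisfying \eqref{chord} such that $T\circ\gamma_1$ and $T\circ\gamma_2$ both have length at least $2\pi$.}

\begin{proof}
The convex hulls of $\Gamma_1$ and $\Gamma_2$ are compact. If they were disjoint, a hyperplane would strictly separate them, and it would cut $S^3$ in a round sphere splitting the link. So they have a common point $p$. A unit vector is not a convex combination of other unit vectors, and $\Gamma_1\cap\Gamma_2=\emptyset$, so $|p|<1$.

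Write points of $\R^4=\R\times\R^3$ as $x=(x_0,\bar x)$. After a rotation, $p=(\tau,0)$ with $0\leq\tau<1$. For $x\in S^3$ set
$$
T(x)=\frac{\big(x_0-\tau,\ \sqrt{1-\tau^2}\,\bar x\big)}{1-\tau x_0}\quad\mbox{and}\quad\mu(x)=\frac{\sqrt{1-\tau^2}}{1-\tau x_0}.
$$
(This is a translation of the Klein model of hyperbolic space, taking $p$ to the origin.) From
$$
(1-\tau x_0)(1-\tau y_0)-(x_0-\tau)(y_0-\tau)=(1-\tau^2)(1-x_0y_0)
$$
we obtain
$$
1-\langle T(x),T(y)\rangle=\mu(x)\mu(y)\,(1-\langle x,y\rangle).
$$
The case $x=y$ shows that $T$ maps $S^3$ to itself, and the general case is then \eqref{chord}. Replacing $\tau$ by $-\tau$ gives the inverse of $T$.

Fix $i\in\{1,2\}$ and write $p=\sum_k a_kx^k$ as a convex combination of points $x^k\in\Gamma_i$. The numerator of $T$ is an affine map that vanishes at $p$, so
$$
\sum_k a_k(1-\tau x^k_0)\,T(x^k)=0.
$$
The coefficients are nonnegative and not all zero. Thus the origin lies in the convex hull of $T(\Gamma_i)$, and Lemma \ref{hemisphere} applies.
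\end{proof}

\section{Join map}\label{join}

In this section we show that a non-split link sweeps out almost all of $S^3$, and we turn this into an integral inequality.

\subsection{Definition} The {\it join map} of a link $(\gamma_1,\gamma_2)$ in $S^3$ is
$$
g:S^1\times S^1\times(0,\infty)\to S^3,\quad g(s,t,\lambda)=\frac{\gamma_1(s)-\lambda\gamma_2(t)}{|\gamma_1(s)-\lambda\gamma_2(t)|}.
$$
The denominator could vanish only if $\lambda=1$ and $\gamma_1(s)=\gamma_2(t)$. Hence $g$ is well defined and locally Lipschitz.

\subsection{Lemma}\label{covering}{\em If the link is non-split, then the image of $g$ contains every $q\in S^3$ such that $q,-q\notin\Gamma_1\cup\Gamma_2$. In particular, the image has full measure in $S^3$.}

\begin{proof}
Suppose that such a point $q$ is not in the image. The link lies in $S^3\setminus\{q,-q\}$, where we use the polar coordinates
$$
(r,\omega)\mapsto(\cos r)\,q+(\sin r)\,\omega,\quad r\in(0,\pi),\quad\omega\in S^2=S^3\cap q^\perp.
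$$
Let $x\in\Gamma_1$ and $y\in\Gamma_2$ lie on the same meridian, with coordinates $(r_1,\omega)$ and $(r_2,\omega)$. Then $r_1\neq r_2$ and
$$
(\sin r_2)\,x-(\sin r_1)\,y=\sin(r_2-r_1)\,q.
$$
If $r_1<r_2$, this exhibits $q$ as a value of $g$, with $\lambda=\sin r_1/\sin r_2$. Therefore $r_1>r_2$.

Since $\Gamma_1$ and $\Gamma_2$ are compact, for each $\omega$ we can choose $c_\omega\in(0,\pi)$ such that the meridian of $\omega$ misses the compact set
$$
(\Gamma_1\cap\{r\leq c_\omega\})\cup(\Gamma_2\cap\{r\geq c_\omega\}).
$$
The meridians over a neighborhood $U_\omega$ of $\omega$ miss this set too. Take a finite smooth partition of unity $\{\phi_k\}$ on $S^2$ with $\phi_k$ supported in $U_{\omega_k}$, and put $\rho=\sum_k c_{\omega_k}\phi_k:S^2\to(0,\pi)$. Then $r>\rho(\omega)$ on $\Gamma_1$ and $r<\rho(\omega)$ on $\Gamma_2$. The graph $\{r=\rho(\omega)\}$ is thus a smooth sphere that splits the link, a contradiction.

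The last assertion holds because rectifiable curves have zero volume.
\end{proof}

Set $\alpha(s,t)=d(\gamma_1(s),\gamma_2(t))\in(0,\pi]$, and define
$$
K(\alpha)=\frac{(\pi-\alpha)\cos\alpha+\sin\alpha}{\sin^2\alpha}\quad\mbox{for }0<\alpha<\pi,\qquad K(\pi)=0.
$$

\subsection{Proposition}\label{volume}{\em Every non-split link in $S^3$ satisfies
$$
\int_{S^1\times S^1}K(\alpha(s,t))\,|\gamma_1'(s)||\gamma_2'(t)|\,ds\,dt\geq 4\pi^2.
$$}

\begin{proof}
By the area formula \cite[3.2.3]{federer}, the volume of the image of a locally Lipschitz map between $3$-manifolds is at most the integral of the absolute value of its Jacobian. So Lemma \ref{covering} gives
\begin{equation}\label{area}
2\pi^2={\rm vol}(S^3)\leq\int_{S^1\times S^1}\int_0^\infty|{\rm Jac}\,g|\,d\lambda\,ds\,dt.
\end{equation}

Fix $(s,t)$ such that $\gamma_1'(s)$ and $\gamma_2'(t)$ exist, and let $N=\gamma_1-\lambda\gamma_2$. Each partial derivative of $g=N/|N|$ equals the corresponding derivative of $N$ divided by $|N|$, plus a multiple of $g$. Hence
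\begin{align*}
|{\rm Jac}\,g|&=|\det(g,\partial_sg,\partial_tg,\partial_\lambda g)|=\frac{|\det(N,\gamma_1',\lambda\gamma_2',\gamma_2)|}{|N|^4}\\
&=\frac{\lambda\,|\det(\gamma_1,\gamma_1',\gamma_2',\gamma_2)|}{|N|^4}\leq\frac{\lambda\sin\alpha}{|N|^4}\,|\gamma_1'||\gamma_2'|,
\end{align*}
because $\gamma_1$ and $\gamma_2$ span a parallelogram of area $\sin\alpha$.

If $\alpha=\pi$ the Jacobian vanishes. If $\alpha<\pi$ we substitute
$$
\lambda=\cos\alpha-\sin\alpha\cot\theta=\frac{\sin(\theta-\alpha)}{\sin\theta},\quad\alpha<\theta<\pi.
$$
Then
$$
|N|^2=(\lambda-\cos\alpha)^2+\sin^2\alpha=\frac{\sin^2\alpha}{\sin^2\theta}\quad\mbox{and}\quad d\lambda=\frac{\sin\alpha}{\sin^2\theta}\,d\theta,
$$
so that
$$
\int_0^\infty\frac{\lambda\sin\alpha}{|N|^4}\,d\lambda=\frac{1}{\sin^2\alpha}\int_\alpha^\pi\sin(\theta-\alpha)\sin\theta\,d\theta=\frac{K(\alpha)}{2}.
$$
In both cases the inner integral in \eqref{area} is at most $\frac12K(\alpha)|\gamma_1'||\gamma_2'|$.
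\end{proof}

\section{Energy estimate}

We next compare $K$ with the kernel of the energy, which is $1/(2-2\cos\alpha)$.

\subsection{Lemma}\label{kernel}{\em For every $\alpha\in(0,\pi]$ we have
$$
K(\alpha)\leq\frac{\pi}{2-2\cos\alpha}-\frac{\pi-2}{2},
$$
with equality only at $\alpha=\pi/2$.}

\begin{proof}
At $\alpha=\pi$ the claim reads $0<1-\pi/4$. For $\alpha<\pi$ put $\beta=\pi/2-\alpha$. The right-hand side minus the left-hand side, multiplied by $\sin^2\alpha=\cos^2\beta$, equals
\begin{align*}
f(\beta)&=\frac\pi2(1+\sin\beta)-\frac{\pi-2}{2}\cos^2\beta-\Big(\frac\pi2+\beta\Big)\sin\beta-\cos\beta\\
&=\frac\pi2-\frac{\pi-2}{2}\cos^2\beta-\beta\sin\beta-\cos\beta.
\end{align*}
The function $f$ is even and $f(0)=f(\pi/2)=0$. It remains to show that $f>0$ on $(0,\pi/2)$, where
$$
f'(\beta)=\beta\cos\beta\left((\pi-2)\frac{\sin\beta}{\beta}-1\right).
$$
On this interval the last factor decreases strictly from $\pi-3>0$ to $1-4/\pi<0$. So $f$ first increases strictly and then decreases strictly, and it is positive between its two zeros.
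\end{proof}

\subsection{Theorem}\label{estimate}{\em Let $(\gamma_1,\gamma_2)$ be a non-split link in $S^3$ whose components have lengths $L_1$ and $L_2$. Then
$$
E(\gamma_1,\gamma_2)\geq 4\pi+\frac{\pi-2}{2\pi}L_1L_2.
$$
If equality holds, then $\langle\gamma_1(s),\gamma_2(t)\rangle=0$ for all $s,t$.}

\begin{proof}
Proposition \ref{volume} and Lemma \ref{kernel} give
$$
4\pi^2\leq\int_{S^1\times S^1}\left(\frac{\pi}{|\gamma_1-\gamma_2|^2}-\frac{\pi-2}{2}\right)|\gamma_1'||\gamma_2'|\,ds\,dt=\pi E(\gamma_1,\gamma_2)-\frac{\pi-2}{2}L_1L_2.
$$
Since the speeds are positive constants, equality forces $\alpha(s,t)=\pi/2$ almost everywhere, and hence everywhere by continuity.
\end{proof}

\section{Proof of the Main Theorem}

Send the link to $S^3$ by inverse stereographic projection, and then apply the map $T$ of Proposition \ref{normalization}. Both maps are conformal and preserve the energy, and the resulting link is non-split. We still call it $(\gamma_1,\gamma_2)$. Now $L_1,L_2\geq2\pi$, so Theorem \ref{estimate} gives
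\begin{equation}\label{final}
E(\gamma_1,\gamma_2)\geq 4\pi+\frac{\pi-2}{2\pi}L_1L_2\geq 4\pi+2\pi(\pi-2)=2\pi^2.
\end{equation}

For the rigidity statement, assume that $E(\gamma_1,\gamma_2)=2\pi^2$. Both inequalities in \eqref{final} are then equalities. Thus $L_1=L_2=2\pi$, and by Theorem \ref{estimate} the linear spans $V_1$ of $\Gamma_1$ and $V_2$ of $\Gamma_2$ are orthogonal. Each has dimension at least two, because a nonconstant curve in $S^3$ cannot lie in a line. So they are orthogonal planes.

After an orthogonal transformation of $\R^4$ we can therefore write the unit speed parametrizations as $\gamma_i=\hat\gamma_i\circ\theta_i$. Here $\theta_i:[0,2\pi]\to\R$ is $1$-Lipschitz and $\theta_i(2\pi)-\theta_i(0)\in2\pi\Z$.

Suppose $\theta_i(2\pi)=\theta_i(0)$ for some $i$. The range of $\theta_i$ is then an interval of length at most $\pi$, so $\Gamma_i$ lies in a closed half circle. That is, $\langle\gamma_i,e\rangle\geq0$ for some unit vector $e\in V_i$. The other component is orthogonal to $e$, so $\langle g,e\rangle$ does not change sign. The image of the join map then misses an open hemisphere, contrary to Lemma \ref{covering}.

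Hence $|\theta_i(2\pi)-\theta_i(0)|\geq2\pi$ for $i=1,2$. As $\theta_i$ is $1$-Lipschitz, it follows that $\theta_i(s)=\theta_i(0)\pm s$. So $(\gamma_1,\gamma_2)$ is the standard Hopf link up to orientation and reparametrization, and we take $F$ to be the composition of the conformal maps applied above. \qed

\subsection{Remark} For smooth embedded links, the linking integral on $S^3$ \cite[Section 4]{shonkwiler-vela-vick} reads
$$
{\rm lk}(\gamma_1,\gamma_2)=\frac{1}{4\pi^2}\int_{S^1\times S^1}\frac{K(\alpha)}{\sin\alpha}\det(\gamma_1,\gamma_1',\gamma_2,\gamma_2')\,ds\,dt.
$$
For such links, Proposition \ref{volume} therefore holds with $4\pi^2|{\rm lk}(\gamma_1,\gamma_2)|$ in place of $4\pi^2$. When the linking number is nonzero, the same proof then improves the Gauss bound to
$$
E(\gamma_1,\gamma_2)\geq 2\pi^2+4\pi\big(|{\rm lk}(\gamma_1,\gamma_2)|-1\big).
$$

\end{document}
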